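\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ch}{\mathsf{Ch}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{other}{Theorem}
\renewcommand{\theother}{\Alph{other}}

\begin{document}

\title{The Painlev\'e problem for monogenic functions and other elliptic systems in $\R^d$}
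\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a compact set in $\R^d$, $d\geq 2$. We prove that $E$ is removable for bounded monogenic functions if and only if it is removable for Lipschitz harmonic functions, and that the two associated capacities are comparable. The same holds for all operators of Dirac type, for Lipschitz solutions of the Lam\'e system, and for small perturbations of these. As a corollary, the removable sets are characterized in terms of $\beta$-numbers, and the capacities are semiadditive and bi-Lipschitz invariant up to constants. We also identify the removable sets for bounded harmonic vector fields and for Stokes flows with bounded velocity gradient and pressure.
\end{abstract}

\maketitle

\section{Introduction}

Let $d=n+1\geq 2$ and $m\geq1$. By an elliptic system of order $m$ we mean an operator $L=\sum_{|\alpha|=m}A_\alpha\partial^\alpha$, where the $A_\alpha$ are real $N\times N$ matrices and $L(\xi)=\sum A_\alpha\xi^\alpha$ is invertible for all $\xi\in\R^d\setminus\{0\}$. Complex systems are included by separating real and imaginary parts. A compact set $E\subset\R^d$ is \emph{$L$-removable} if, for every open set $U\supset E$, each $u\in W^{m-1,\infty}(U;\R^N)$ that solves $Lu=0$ in $U\setminus E$ solves it in $U$. Thus we deal with bounded solutions when $m=1$ and with Lipschitz solutions when $m=2$. The Painlev\'e problem for $L$ asks for a geometric description of these sets.

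Such a system has a fundamental matrix $\Gamma$ for which $K=\nabla^{m-1}\Gamma$ has Fourier transform $((i\xi)^\alpha L(i\xi)^{-1})_{|\alpha|=m-1}$. The function $K$ is odd, homogeneous of degree $-n$ and smooth away from the origin. We define
\[
\gamma_L(E)=\sup\{|\langle T,1\rangle|\colon \supp T\subset E,\ \|K*T\|_\infty\leq 1\},
\]
where $T$ is an $\R^N$-valued distribution. The set $E$ is $L$-removable exactly when $\gamma_L(E)=0$ (see Section \ref{S:cor}). For $L=\bar\partial$ this is analytic capacity, up to normalization. For $L=\Delta$ we write $\Phi$ for the fundamental solution and $R=\nabla\Phi=c\,x/|x|^d$ for the Riesz kernel. Then $\kappa=\gamma_\Delta$ is the Lipschitz harmonic capacity of Paramonov \cite{Pa}; see also \cite{MP}.

The case of the Laplacian is now well understood. For a positive measure $\sigma$, put
\[
\theta_\sigma(x,r)=\frac{\sigma(B(x,r))}{r^n},\qquad
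\beta_\sigma(x,r)^2=\inf_{\pi}\frac1{r^n}\int_{B(x,r)}\frac{\dist(y,\pi)^2}{r^2}\,d\sigma(y),
\]
where $\pi$ runs over all affine hyperplanes. Let $\Sigma$ be the class of compactly supported positive measures $\sigma$ such that
\[
\sup_{r>0}\theta_\sigma(x,r)+\left(\int_0^\infty\beta_\sigma(x,r)^2\,\theta_\sigma(x,r)\,\frac{dr}r\right)^{1/2}\leq 1\quad\text{for all }x\in\supp\sigma,
\]
and set $\Capa(A)=\sup_{\sigma\in\Sigma}\sigma(A)$ for Borel sets $A$. We call \emph{kernel} any odd function $k$, with scalar, vector or matrix values, that is homogeneous of degree $-n$ and smooth away from the origin. We write $[k]=\max_{0\leq j\leq 2}\sup_{|x|=1}|\nabla^jk(x)|$. Using the corona decomposition of Azzam and Tolsa \cite{AT}, Girela-Sarri\'on showed that one geometric condition controls all kernels at once.

\begin{other}[\cite{GS}]\label{T:A}
If $\sigma\in\Sigma$ and $k$ is a scalar kernel, the operators $f\mapsto\int_{|\cdot-y|>\epsilon}k(\cdot-y)f(y)\,d\sigma(y)$ are bounded in $L^2(\sigma)$ with norm at most $C_d[k]$, for all $\epsilon>0$.
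\end{other}

The dependence on $[k]$ is recorded in \cite[Theorem 1.2 and Corollary 1.4]{DT}. Girela-Sarri\'on deduced a lower bound for $\kappa$. The converse bound, which rests on Volberg's work \cite{Vo}, is due to D\k{a}browski and Tolsa. The case of finite measure had been settled earlier.

\begin{other}[{\cite[Corollaries 1.5 and 1.6]{DT}}]\label{T:B}
For compact sets $E\subset\R^d$ we have $\kappa(E)\approx\Capa(E)$. Moreover, $\kappa(f(E))\approx\kappa(E)$ for every bi-Lipschitz map $f\colon\R^d\to\R^d$, with constants depending on $d$ and on the bi-Lipschitz constant.
\end{other}

\begin{other}[\cite{DM} for $d=2$, \cite{NToV}]\label{T:C}
If $E$ is compact and $\H^n(E)<\infty$, then $\kappa(E)=0$ if and only if $E$ is purely $n$-unrectifiable.
\end{other}

In the plane, Tolsa's theorem \cite{To1} shows that analytic capacity is comparable to $\kappa$, and Paramonov and Tolsa \cite{PT} extended this to second order elliptic equations with complex coefficients. We refer to \cite{To3} for a recent survey.

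In higher dimensions, the counterparts of analytic functions are the monogenic functions \cite{BDS}. They take values in the Clifford algebra generated by $\mathbf e_1,\dots,\mathbf e_d$ and are annihilated by the Dirac operator $\sum_j\mathbf e_j\partial_j$. Gradients of harmonic functions are monogenic, so a set that is removable for bounded monogenic functions has $\kappa(E)=0$. As far as we know, the converse has remained open for $d\geq 3$, even when $\H^n(E)<\infty$. The method of \cite{To1,Vo} relies on a $Tb$ theorem, in which one divides by averages of $b$. For a system, $b$ is a vector, and a nonzero element of a Clifford algebra need not be invertible.

We solve this problem for an open class of systems. Define
\[
\eta(L)=\sup_{e\in\R^N,\ |e|=1}\ \inf_{\Pi}\ [R-\Pi Ke],
\]
where $\Pi$ runs over all constant linear maps from the target space of the vector kernel $Ke$ to $\R^d$. So $\eta(L)=0$ when the Riesz kernel can be recovered linearly from each $Ke$.

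\begin{theorem}\label{T:main}
For every elliptic system $L$ and every compact $E\subset\R^d$ we have $\gamma_L(E)\gtrsim\kappa(E)$. There is $\epsilon_d>0$, depending only on $d$, such that if $\eta(L)<\epsilon_d$, then
\[
\gamma_L(E)\approx\kappa(E)\approx\sup_{\sigma\in\Sigma}\sigma(E).
\]
The implicit constants depend only on $L$.
\end{theorem}

The hypothesis holds in the following cases.
\begin{enumerate}
\item \emph{Operators of Dirac type}: $L=\sum A_j\partial_j$ with $L(\xi)L(\xi)^t=|\xi|^2I$. Here $Ke=\sum_jR_jA_j^te$ and the vectors $A_j^te$ are orthonormal, so $R_j=(A_j^te)\cdot Ke$ and $\eta(L)=0$. This covers the Dirac operator in every dimension, and the operator $\dd+\dd^*$ on differential forms.
\item \emph{The Lam\'e system} $L=a\Delta+b\nabla\dv$, with $a(a+b)\neq0$. If $u=\Gamma e$, then $(a+b)\dv u=e\cdot R$ and $a(\partial_ju_l-\partial_lu_j)=R_je_l-R_le_j$. Since $R_j=(e\cdot R)e_j+\sum_l(R_je_l-R_le_j)e_l$, again $\eta(L)=0$.
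\item \emph{Small perturbations}. The kernel $K$ depends continuously on the coefficients of $L$ in the norm $[\,\cdot\,]$. By compactness of the unit sphere of $\R^N$, the condition $\eta(L)<\epsilon_d$ is open. In particular it holds for weakly anisotropic elasticity, and for $\dv(A\nabla)$ with a constant complex matrix $A$ close to the identity.
\end{enumerate}

\begin{corollary}\label{C:1}
Suppose that $\eta(L)<\epsilon_d$, and let $E\subset\R^d$ be compact.
\begin{enumerate}
\item $E$ is $L$-removable if and only if it supports no nonzero measure from $\Sigma$.
\item If $\H^n(E)<\infty$, then $E$ is $L$-removable if and only if it is purely $n$-unrectifiable.
\item If $E=\bigcup_{i\geq1} E_i$ with $E_i$ compact, then $\gamma_L(E)\lesssim\sum_i\gamma_L(E_i)$. Also, $\gamma_L(f(E))\approx\gamma_L(E)$ for bi-Lipschitz maps $f$, with constants depending on $L$ and on the bi-Lipschitz constant.
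\end{enumerate}
\end{corollary}

\begin{corollary}\label{C:2}
For a compact set $E\subset\R^d$, each of the following statements is equivalent to $\kappa(E)=0$.
\begin{enumerate}
\item For every open $U\supset E$, a field $v\in L^\infty(U;\R^d)$ with $\dv v=0$ and $\curl v=0$ in $U\setminus E$ satisfies these equations in $U$.
\item For every open $U\supset E$, a pair $u\in W^{1,\infty}(U;\R^d)$, $p\in L^\infty(U)$ with $\Delta u=\nabla p$ and $\dv u=0$ in $U\setminus E$ satisfies these equations in $U$.
\end{enumerate}
\end{corollary}

The method also gives an analog of the rectifiability of the jump set of a $BV$ function. It applies, for instance, to bounded vector fields whose divergence and curl are measures.

\begin{theorem}\label{T:2}
Suppose that $\eta(L)<\epsilon_d$, $u\in W^{m-1,\infty}(U;\R^N)$, and $\nu=Lu$ is a Radon measure in the open set $U$. Then $|\nu|(E)=0$ for every compact $E\subset U$ with $\kappa(E)=0$, and the set
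$\{x\in U\colon\limsup_{r\to0}r^{-n}|\nu|(B(x,r))>0\}$
is $n$-rectifiable.
\end{theorem}

We do not know whether the hypothesis on $\eta(L)$ can be dropped. In particular, we do not settle the case of arbitrary anisotropic elasticity or of arbitrary complex coefficients.

Our starting point is the idea of \cite{GS}. Since the same measures work for all kernels, every maximal singular integral satisfies a weak type inequality with respect to the single set function $\Capa$ (Lemma \ref{L:weak}). This gives the lower bound for $\gamma_L$, and it lets us absorb error terms whatever their kernel is. (For operators of Dirac type, only the Riesz kernel appears in these terms.) As in \cite{GS}, we then work with generations of stopping balls that satisfy a packing condition. The Whitney decomposition of a level set of a potential, and the induction on the best constant, come from \cite{To1}. The new step is to run many generations and to pick one in which the vector charges inside a typical ball are almost parallel. There $T$ is close to a constant vector times a positive measure, and a Lipschitz truncation in the spirit of \cite{AF} takes the place of a vector valued $Tb$ theorem.

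The paper is organized as follows. Section 2 collects the tools, and Section 3 constructs the stopping balls. In Section 4 we state the Main Lemma and deduce Theorem \ref{T:main}. The Main Lemma is proved in Sections 5--7. Sections 8 and 9 contain the proofs of the corollaries and of Theorem \ref{T:2}.

\section{Preliminaries}

\subsection{Notation}
\begin{itemize}
\item The constants $C$ and those implicit in $\lesssim$ and $\approx$ may depend on $d$ and $L$. They never depend on the parameter $D$ introduced in Section 3. We write $C_d$ for constants depending only on $d$, and $C_D$ for constants depending on $d$ and $D$.
\item $B(x,r)$ is an open ball. If $Q$ is a ball, $z_Q$ and $r_Q$ are its center and radius, and $\lambda Q$ is the concentric ball of radius $\lambda r_Q$.
\item $\|\nu\|$ is the total variation of a measure $\nu$, and $|E|$ is the Lebesgue measure of $E$. Integrable functions are identified with measures.
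\end{itemize}

\subsection{Some useful estimates}
Fix a radial function $\rho\in C_c^\infty(B(0,1))$ with $\rho\geq0$, $\int\rho=1$ and $\rho>0$ on $\overline{B}(0,1/2)$. Put $\rho_r=r^{-d}\rho(\cdot/r)$ and $k_r=k*\rho_r$. For every kernel $k$,
\begin{equation}\label{E:ker}
|\nabla^jk_r(x)|\lesssim\frac{[k]}{(r+|x|)^{n+j}},\qquad
|\nabla^j(k_r-k)(x)|\lesssim\frac{[k]\,r}{|x|^{n+j+1}}\ \text{ if }|x|\geq r\qquad(j=0,1).
\end{equation}
For a finite measure $\nu$ we define
\[
k_*\nu(x)=\sup_{r>0}|k_r*\nu(x)|,\qquad M\nu(x)=\sup_{r>0}\frac{|\nu|(B(x,r))}{r^n},\qquad \N\nu=R_*\nu+M\nu .
\]
In $\N\nu$ the measure is either scalar or $\R^d$-valued. In the second case $R*\nu$ means $\sum_jR_j*\nu_j$. For a compactly supported $\R^N$-valued distribution $T$ we also set
\[
\G T(x)=\sup_{r>0}\bigl(|K_r*T(x)|+r|\rho_r*T(x)|\bigr).
\]
These operators are sublinear and produce lower semicontinuous functions. Summing over dyadic annuli, we get
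\begin{equation}\label{E:annuli}
\int\frac{r\,d|\nu|(y)}{(r+|x-y|)^{n+1}}+\int_{B(x,r)}\frac{d|\nu|(y)}{r^{1/2}|x-y|^{n-1/2}}\lesssim M\nu(x).
\end{equation}

The set function $\Capa$ is monotone and countably subadditive. A ball of radius $r$ has $\Capa\gtrsim r^n$, as one sees by using a small multiple of $\H^n$ on a flat disc. Finally, $\|R*\chi_E\|_\infty\lesssim|E|^{1/d}$, and so
\begin{equation}\label{E:leb}
|E|\lesssim|E|^{1/d}\kappa(E).
\end{equation}

\subsection{The weak type inequality}

\begin{lemma}\label{L:weak}
For every kernel $k$, every finite measure $\nu$ and every $\lambda>0$,
\[
\Capa(\{k_*\nu>\lambda\})\leq C_1[k]\frac{\|\nu\|}\lambda,\qquad \Capa(\{M\nu>\lambda\})\leq C_d\frac{\|\nu\|}\lambda,
\]
where $C_1$ depends only on $d$ and on the number of entries of $k$. Hence $\Capa(\{\N\nu>\lambda\})\lesssim\|\nu\|/\lambda$ and $\Capa(\{\G\nu>\lambda\})\lesssim\|\nu\|/\lambda$.
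\end{lemma}

\begin{proof}
We may assume that $k$ is scalar and $[k]=1$. Let $\sigma\in\Sigma$. Then $\sigma(B(x,r))\leq2^nr^n$ for all $x$ and $r$, so the $5r$-covering theorem gives $\sigma(\{M\nu>\lambda\})\leq C_d\|\nu\|/\lambda$.

We use the following result of Nazarov, Treil and Volberg \cite{NTV} (see also \cite[Theorem 2.21]{To2}). If a Calder\'on--Zygmund operator is bounded in $L^2(\sigma)$ and $\sigma$ has growth of degree $n$, then its maximal truncation maps finite measures into $L^{1,\infty}(\sigma)$. The bound depends only on $d$, the $L^2$ norm, and the kernel and growth constants. This applies to $k$ by Theorem \ref{T:A}. By \eqref{E:ker} and \eqref{E:annuli},
\[
k_*\nu(x)\leq\sup_{r>0}\Bigl|\int_{|x-y|>r}k(x-y)\,d\nu(y)\Bigr|+C_dM\nu(x).
\]
It remains to take the supremum over $\sigma$, and to note that $\G\nu\leq K_*\nu+C_dM\nu$.
\end{proof}

\subsection{Localization}
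Taking Fourier transforms, we see that for compactly supported $v$ and $T$,
\begin{equation}\label{E:inv}
\nabla^{m-1}v=K*Lv,\qquad T=\sum_{j}\tilde A_j\partial_j(K*T),
\end{equation}
where the constant matrices $\tilde A_j$ are chosen so that $L=\sum_j\tilde A_j\partial_j\nabla^{m-1}$. The next lemma is a version of Vitushkin's localization \cite{Vi}.

\begin{lemma}\label{L:loc}
Let $T$ be compactly supported, with $\|K*T\|_\infty\leq1$. Then $\G T\lesssim1$ everywhere. If $\varphi$ is a smooth scalar function supported in a closed ball $Q$, then
\[
\|K*(\varphi T)\|_\infty\lesssim r_Q\|\nabla\varphi\|_\infty .
\]
\end{lemma}

\begin{proof}
Let $F=K*T$. Then $K_r*T=F*\rho_r$, and \eqref{E:inv} gives $r|\rho_r*T|\lesssim r\|\nabla\rho_r\|_1\lesssim1$. So $\G T\lesssim1$.

For the second claim we may mollify and assume that $T$ is smooth. Put $r=r_Q$ and normalize so that $r\|\nabla\varphi\|_\infty=1$; then $|\varphi|\leq1$. For fixed $x$,
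\[
K*(\varphi T)(x)=\varphi(x)\bigl(F(x)-F*\rho_r(x)\bigr)+\int\Psi(y)T(y)\,dy,
\]
where $\Psi(y)=(\varphi(y)-\varphi(x))K(x-y)+\varphi(x)K_r(x-y)$. The function $\Psi$ is in $W^{1,1}_{loc}$ and tends to $0$ at infinity, while $F(y)=O(|y|^{-n})$. By \eqref{E:inv} and integration by parts, $|\int\Psi T|\lesssim\|\nabla\Psi\|_1$.

If $x\notin2Q$, then $\Psi$ is supported in $Q$ and $|\nabla\Psi|\lesssim r^{-d}$. If $x\in2Q$, then $|\nabla\Psi(y)|\lesssim r^{-1}|x-y|^{-n}$ for $|x-y|\leq4r$. For $|x-y|>4r$ we have $\Psi(y)=\varphi(x)(K_r-K)(x-y)$, and so $|\nabla\Psi(y)|\lesssim r|x-y|^{-d-1}$. In both cases $\|\nabla\Psi\|_1\lesssim1$.
\end{proof}

\subsection{Duality}
The following argument is of the type introduced by Davie and {\O}ksendal \cite{DO}.

\begin{lemma}\label{L:dual}
Let $k$ be a nonzero kernel with values in $\R^p$, let $E\neq\emptyset$ be compact, and let $t>0$. At least one of the following holds:
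\begin{enumerate}
\item there is a positive measure $\mu$ on $E$ with $\|\mu\|=t$ and $\|k*\mu\|_\infty\leq1$;
\item there is $V\in C_c^\infty(\R^d;\R^p)$ with $\|V\|_1\leq t$ and $\sum_ik_i*V_i>1$ on $E$.
\end{enumerate}
There is $c>0$, depending on $k$, such that $(1)$ holds whenever $t\leq c\,\kappa(E)$. If $k=R$ and $t>\kappa(E)$, then $(2)$ holds.
\end{lemma}

\begin{proof}
Suppose that (2) fails. Then the functions $\sum k_i*V_i$, with $\|V\|_1\leq t$, form a symmetric convex subset of $C(E)$ that misses the open convex set $\{f>1\}$. A separating functional is bounded below on the latter set, so we may take it to be a probability measure $\sigma$. Thus $|\int V\cdot(k*\sigma)\,dx|\leq1$ whenever $\|V\|_1\leq t$, and $\mu=t\sigma$ satisfies (1).

If (2) holds, then $E\subset\{k_*V>1\}$, and Theorem \ref{T:B} and Lemma \ref{L:weak} give $\kappa(E)\leq C(k)\,t$. So (1) holds for $t<\kappa(E)/C(k)$. If (1) holds with $k=R$, then $\kappa(E)\geq t$ by definition.
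\end{proof}

\section{The stopping time decomposition}

Let $D\geq10$ be an integer, to be chosen in Section 7. Given a bounded open set $\Omega\neq\emptyset$, take the maximal dyadic cubes $I$ with $\dist(I,\Omega^c)\geq2D\diam I$. Let $\W(\Omega)$ be the family of the closed balls $Q$ concentric with these cubes, with $r_Q=\diam I$. Then $2Dr_Q\leq\dist(z_Q,\Omega^c)\leq5Dr_Q$. Hence, if $4Q$ and $4Q'$ meet, their radii differ by a factor of at most $6$. The usual Whitney construction therefore gives:
\begin{enumerate}
\item[(W1)] $DQ\subset\Omega$, and $6DQ$ meets $\Omega^c$.
\item[(W2)] $\sum_Q\chi_{4Q}\leq C_d$, and each compact subset of $\Omega$ meets finitely many balls.
\item[(W3)] There are smooth functions $\varphi_Q\geq0$ supported in $Q$, with $|\nabla\varphi_Q|\leq C_d/r_Q$ and $\sum_Q\varphi_Q=1$ on $\Omega$.
\end{enumerate}
Note that $C_d$ does not depend on $D$.

Let $E$ be compact with $\kappa(E)>0$. By Lemma \ref{L:dual}, there is $V\in C_c^\infty(\R^d;\R^d)$ with
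\[
\|V\|_1\leq2\kappa(E),\qquad R*V>1\ \text{ on }E.
\]
For a small $\vartheta\in(0,1)$ we set
\[
\lambda_j=\vartheta^{D+1-j},\qquad\Omega_j=\{\N V>\lambda_j\}\qquad(0\leq j\leq D+1).
\]
These sets are bounded and open, and $\Omega_0\supset\dots\supset\Omega_{D+1}\supset E$. For $0\leq j\leq D$, let $\W_j$ be the finite family of balls from $\W(\Omega_j)$ that meet $E$. We regard balls from different generations as distinct, each with its own $\varphi_Q$.

\begin{lemma}\label{L:pack}
There is $\vartheta$, depending only on $d$ and $D$, such that the following holds for $0\leq j\leq D$.
\begin{enumerate}
\item $\sum_{Q\in\W_j}\kappa(E\cap Q)\lesssim\kappa(E)$.
\item $\sum_{Q\in\W_j}\Capa(\Omega_{j+1}\cap2Q)\lesssim\kappa(E)/\lambda_0$.
\item If $j<D$ and $Q\in\W_j$ meets $P\in\W_{j+1}$, then $r_P\leq r_Q/(2D)$ and $DP\subset\Omega_{j+1}\cap2Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $Q\in\W_j$ and $y\in6DQ\setminus\Omega_j$, so that $\N V(y)\leq\lambda_j$. Let $V'=V\chi_{\R^d\setminus4Q}$. We claim that
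\begin{equation}\label{E:far}
\N V'(x)\leq C_D\lambda_j\quad\text{for all }x\in2Q.
\end{equation}
Note that $|x-y|\leq8Dr_Q$. A ball $B(x,r)$ that is not contained in $4Q$ has $r\geq2r_Q$, and so it lies in $B(y,5Dr)$. Thus $MV'(x)\leq(5D)^n\lambda_j$. Next, given $r>0$, put $s=\max(r,r_Q)$. For all $z$,
\[
\bigl|\chi_{\R^d\setminus4Q}(z)R_r(x-z)-R_s(y-z)\bigr|\leq\frac{C_D\,s}{(s+|y-z|)^{n+1}}.
\]
Indeed, if $|y-z|\leq20Ds$, both terms are at most $C_ds^{-n}$ by \eqref{E:ker}. Otherwise $z\notin4Q$, and \eqref{E:ker} lets us compare both terms with $R(y-z)$. Integrating against $|V|$ and using \eqref{E:annuli}, we get $|R_r*V'(x)|\leq R_*V(y)+C_DMV(y)$. This proves \eqref{E:far}.

Take $\vartheta$ so small that the right side of \eqref{E:far} is at most $\lambda_{j+1}/2$. If $\lambda\geq\lambda_{j+1}$, then $\N(V\chi_{4Q})>\lambda/2$ on $\{\N V>\lambda\}\cap2Q$. By Lemma \ref{L:weak},
\begin{equation}\label{E:local}
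\Capa(\{\N V>\lambda\}\cap2Q)\leq\frac{C_d}\lambda\int_{4Q}|V|\,dx.
\end{equation}
Taking $\lambda=1$ and using Theorem \ref{T:B} and (W2), we obtain (1). Taking $\lambda=\lambda_{j+1}$, we obtain (2).

For (3), let $s=\min(r_P,r_Q)$. The set $P\cap2Q\subset\Omega_{j+1}\cap2Q$ contains a ball of radius $s/2$. Also, $4Q\subset B(y,11Dr_Q)$, so $\int_{4Q}|V|\leq C_D\lambda_jr_Q^n$. Then \eqref{E:local} gives $s^n\leq C_D\vartheta r_Q^n$. For $\vartheta$ small this forces $s=r_P\leq r_Q/(2D)$, and hence $DP\subset2Q$. The inclusion $DP\subset\Omega_{j+1}$ is (W1).
\end{proof}

\section{The main lemma}

We first work with bounded densities, so that the best constant is finite a priori. Fix a closed ball $B_0$ and a number $t_0>0$. For compact $E\subset B_0$, let $\A(E)$ be the set of $T\in L^\infty(\R^d;\R^N)$ that vanish outside $E$ and satisfy $\|T\|_\infty\leq t_0$ and $\|K*T\|_\infty\leq1$. Let $\Lambda$ be the least constant such that
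\[
\Bigl|\int T\,dx\Bigr|\leq\Lambda\,\kappa(E)\quad\text{for all compact }E\subset B_0\text{ and all }T\in\A(E).
\]
By \eqref{E:leb}, $\Lambda\lesssim t_0|B_0|^{1/d}<\infty$, and $\A(E)=\{0\}$ when $\kappa(E)=0$.

\begin{lemma}[Main Lemma]\label{L:main}
If $\eta(L)<\epsilon_d$, then $\Lambda$ is bounded by a constant that depends only on $L$.
\end{lemma}

Let us deduce Theorem \ref{T:main}. For the lower bound we may assume that $\kappa(E)>0$. We apply Lemma \ref{L:dual} to $k=Ke$, for a fixed unit vector $e$. This gives a measure $\mu$ on $E$ with $\|\mu\|\gtrsim\kappa(E)$ and $\|K*(e\mu)\|_\infty\leq1$. Hence $\gamma_L(E)\gtrsim\kappa(E)$.

For the upper bound, let $T$ be supported in $E$ with $\|K*T\|_\infty\leq1$, and let $t>\kappa(E)$. Take $V$ from Lemma \ref{L:dual}, with $k=R$. By continuity, $R*V>1$ on the closed $\epsilon$-neighborhood $E_\epsilon$ of $E$, for some $\epsilon>0$. So $\kappa(E_\epsilon)\lesssim t$, by Lemma \ref{L:weak} and Theorem \ref{T:B}. For suitable $B_0$ and $t_0$ we have $T*\rho_\epsilon\in\A(E_\epsilon)$, and the Main Lemma gives $|\langle T,1\rangle|=|\int T*\rho_\epsilon|\lesssim t$. Letting $t$ decrease to $\kappa(E)$, we get $\gamma_L(E)\lesssim\kappa(E)$. The last comparison in the theorem is Theorem \ref{T:B}.

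\section{Decomposition of $T$ with respect to the stopping balls}

Fix a compact set $E\subset B_0$ with $\kappa(E)>0$, a function $T\in\A(E)$, and the families $\W_j$ from Section 3. Put
\[
w=\Lambda\kappa(E),\qquad w_Q=\Lambda\kappa(E\cap Q).
\]
Let $\psi\neq0$ be a smooth scalar function supported in a closed ball $Q$. Then $\|\psi\|_\infty\leq r_Q\|\nabla\psi\|_\infty$, so Lemma \ref{L:loc} shows that $\psi T/(Cr_Q\|\nabla\psi\|_\infty)\in\A(E\cap Q)$. Therefore
\begin{equation}\label{E:test}
\Bigl|\int\psi T\,dx\Bigr|\lesssim r_Q\|\nabla\psi\|_\infty\,w_Q .
\end{equation}
For $Q\in\W_j$, define the charge $a_Q=\int\varphi_QT\,dx\in\R^N$, and let $S_j=\sum_{Q\in\W_j}|a_Q|$. By \eqref{E:test} and Lemma \ref{L:pack}(1),
\begin{equation}\label{E:S}
\Bigl|\int T\,dx\Bigr|\leq S_j\lesssim\sum_{Q\in\W_j}w_Q\lesssim w\qquad(0\leq j\leq D).
\end{equation}
The constants here are independent of $j$ and $D$. Since $\sum_{j<D}(S_{j+1}-S_j)\leq S_D$, there is $j<D$ such that
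\begin{equation}\label{E:pigeon}
S_{j+1}\leq S_j+Cw/D.
\end{equation}
We fix this $j$ from now on.

For $Q\in\W_j$, let $\Ch(Q)$ be the family of balls $P\in\W_{j+1}$ that meet $Q$. If $P\in\Ch(Q)$, then $z_P\in2Q$. So each $P$ belongs to at most $C_d$ of these families, and
\begin{equation}\label{E:ch}
\sum_{Q\in\W_j}\sum_{P\in\Ch(Q)}w_P\lesssim w.
\end{equation}
We define
\[
a_{Q,P}=\int\varphi_Q\varphi_PT\,dx,\qquad\nu_Q=\sum_{P\in\Ch(Q)}a_{Q,P}\,\delta_{z_P},\qquad\mu_Q=\sum_{P\in\Ch(Q)}|a_{Q,P}|\,\delta_{z_P}.
\]
Note that $a_Q=\sum_{P\in\Ch(Q)}a_{Q,P}$. Choose a unit vector $e_Q$ with $a_Q\cdot e_Q=|a_Q|$. The next lemma says that, on average, the vectors $a_{Q,P}$ point in the direction $e_Q$.

\begin{lemma}\label{L:align}
We have $\sum_{Q\in\W_j}\|\nu_Q-e_Q\mu_Q\|\lesssim D^{-1/2}w$.
\end{lemma}

\begin{proof}
Apply \eqref{E:test} in the ball $P$ to $\psi=(\varphi_Q-\varphi_Q(z_P))\varphi_P$. By Lemma \ref{L:pack}(3),
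\[
|a_{Q,P}-\varphi_Q(z_P)a_P|\lesssim\frac{r_P}{r_Q}\,w_P\leq\frac{w_P}D.
\]
Since $\sum_Q\varphi_Q(z_P)\leq1$, we deduce from \eqref{E:ch} and \eqref{E:pigeon} that
\[
X:=\sum_{Q\in\W_j}\sum_{P\in\Ch(Q)}|a_{Q,P}|\leq S_{j+1}+\frac{Cw}D\leq S_j+\frac{Cw}D.
\]
In particular $X\lesssim w$. For any vector $a$ and any unit vector $e$ we have $|a-|a|e|^2=2|a|(|a|-a\cdot e)$. Also, $\sum_Q\sum_Pa_{Q,P}\cdot e_Q=S_j$. The Cauchy--Schwarz inequality now gives
\[
\sum_Q\sum_P\bigl|a_{Q,P}-|a_{Q,P}|e_Q\bigr|\leq(2X)^{1/2}(X-S_j)^{1/2}\lesssim D^{-1/2}w.\qedhere
\]
\end{proof}

Next we compare $\nu_Q$ with $\varphi_QT$, away from the compact set
\[
H_Q=\bigcup_{P\in\Ch(Q)}DP\subset\Omega_{j+1}\cap2Q.
\]

\begin{lemma}\label{L:disc}
There is a constant $C_2$, depending only on $L$, such that for all $Q\in\W_j$,
\[
\Capa(\{x\notin H_Q\colon\G\nu_Q(x)>C_2\})\lesssim\frac1D\sum_{P\in\Ch(Q)}w_P.
\]
\end{lemma}

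\begin{proof}
For a smooth scalar function $f$, \eqref{E:test} gives
\[
\Bigl|\int f\varphi_QT\,dy-\int f\,d\nu_Q\Bigr|=\Bigl|\sum_{P\in\Ch(Q)}\int(f-f(z_P))\varphi_Q\varphi_PT\,dy\Bigr|\lesssim\sum_{P\in\Ch(Q)}w_Pr_P\sup_P|\nabla f|.
\]
Fix $x\notin H_Q$, and let $f(y)$ be either an entry of $K_r(x-y)$ or $r\rho_r(x-y)$. In both cases $|\nabla f(y)|\lesssim|x-y|^{-n-1}$, uniformly in $r$. Hence
\[
\G(\nu_Q-\varphi_QT)(x)\lesssim J(x):=\sum_{P\in\Ch(Q)}\frac{w_Pr_P}{|x-z_P|^{n+1}}\,\chi_{\R^d\setminus DP}(x).
\]
By Lemma \ref{L:loc}, applied first to $T$ and then to $\varphi_QT$, we have $\G(\varphi_QT)\lesssim1$. So, for $C_2$ large, the set in the statement is contained in $\{J>1\}$. For every $\sigma\in\Sigma$, the growth of $\sigma$ and \eqref{E:annuli} give $\int J\,d\sigma\lesssim D^{-1}\sum_Pw_P$. The lemma follows from Chebyshev's inequality.
\end{proof}

\section{The estimate of the mass of a positive measure}

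In this section $\mu$ is any finite positive measure supported in a compact set $H\neq\emptyset$.

\begin{lemma}\label{L:trunc}
There is $C_3$, depending only on $d$, such that for all $\tau>0$,
\[
\|\mu\|\leq C_3\tau\bigl(\Capa(H)+\Capa(\{x\notin H\colon\N\mu(x)>\tau\})\bigr).
\]
\end{lemma}

\begin{proof}
All constants in this proof depend only on $d$. Let $u=\Phi*\mu$. By the mean value property, $\Phi-\Phi*\rho_r$ vanishes outside $B(0,r)$. Inside this ball it is bounded by $Cr^{1/2}|z|^{1/2-n}$, also when $d=2$. So \eqref{E:annuli} gives
\[
|u(x)-u*\rho_r(x)|\lesssim rM\mu(x)\qquad(x\notin H).
\]
Moreover, $\nabla(u*\rho_r)=R_r*\mu$. By \eqref{E:ker} and \eqref{E:annuli}, this gradient is bounded by $C\N\mu(x)$ on $B(x,r)$. Taking $r=|x-y|$, we obtain
\begin{equation}\label{E:lip}
|u(x)-u(y)|\lesssim|x-y|\bigl(\N\mu(x)+\N\mu(y)\bigr)\qquad(x,y\notin H).
\end{equation}

Let $G=H\cup\{\N\mu>2^{n+1}\tau\}$, which is a bounded set. By \eqref{E:lip}, the restriction of $u$ to $\R^d\setminus G$ extends to a $C\tau$-Lipschitz function $\tilde u$ on $\R^d$. The distribution $\Delta\tilde u$ is supported in $\overline G$, and $\tilde u-u$ has compact support. Therefore $\langle\Delta\tilde u,1\rangle=\|\mu\|$ and $R*\Delta\tilde u=\nabla\tilde u$. It follows that
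\[
\|\mu\|\lesssim\tau\kappa(\overline G)\lesssim\tau\Capa(\overline G).
\]

It remains to check that $\N\mu(x)>\tau$ for $x\in\overline G\setminus H$. The function $R_*\mu$ is continuous outside $H$, by \eqref{E:ker}. If $|x'-x|<\dist(x,H)/2$, then every ball $B(x',r)$ that meets $H$ lies in $B(x,2r)$, so $M\mu(x')\leq2^nM\mu(x)$. Letting $x'\to x$ within $G$, we get $2^{n+1}\tau\leq2^n\N\mu(x)$, as needed.
\end{proof}

We now define
\[
\epsilon_d=\frac1{4C_1C_3},
\]
where $C_1$ is the constant of Lemma \ref{L:weak} for kernels with values in $\R^d$. The next lemma is the only place where the hypothesis on $\eta(L)$ is used.

\begin{lemma}\label{L:pos}
Suppose that $\eta(L)<\epsilon_d$. Then, for all unit vectors $e\in\R^N$ and all $\lambda>0$,
\[
\|\mu\|\lesssim\lambda\bigl(\Capa(H)+\Capa(\{x\notin H\colon\G(e\mu)(x)>\lambda\})\bigr).
\]
\end{lemma}

\begin{proof}
Choose $\Pi$ so that $k=R-\Pi Ke$ satisfies $[k]<\epsilon_d$. By compactness of the sphere, finitely many maps $\Pi$ serve for all $e$, so we may assume that $|\Pi|\lesssim1$. We have $R_r*\mu=\Pi K_r*(e\mu)+k_r*\mu$. Since $\mu$ is positive, $r^{-n}\mu(B(x,r/2))\lesssim r|\rho_r*(e\mu)(x)|$. Hence
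\[
\N\mu\leq C_4\,\G(e\mu)+k_*\mu,
\]
with $C_4$ depending only on $L$. We apply Lemma \ref{L:trunc} with $\tau=2C_4\lambda$, and find
\[
\|\mu\|\leq C_3\tau\bigl(\Capa(H)+\Capa(\{x\notin H\colon\G(e\mu)(x)>\lambda\})+\Capa(\{k_*\mu>\tau/2\})\bigr).
\]
By Lemma \ref{L:weak}, the last term contributes at most $2C_1C_3\epsilon_d\|\mu\|=\|\mu\|/2$, and it can be absorbed by the left side.
\end{proof}

\section{The proof of the main lemma}

We return to the setting of Section 5. For $Q\in\W_j$ we have
\[
\{\G(e_Q\mu_Q)>C_2+1\}\subset\{\G\nu_Q>C_2\}\cup\{\G(\nu_Q-e_Q\mu_Q)>1\}.
\]
Apply Lemma \ref{L:pos} to $\mu_Q$, $H_Q$ and $e_Q$, with $\lambda=C_2+1$. Together with Lemmas \ref{L:disc} and \ref{L:weak}, it gives
\[
|a_Q|\leq\|\mu_Q\|\lesssim\Capa(\Omega_{j+1}\cap2Q)+\frac1D\sum_{P\in\Ch(Q)}w_P+\|\nu_Q-e_Q\mu_Q\|.
\]
We sum over $Q\in\W_j$, using Lemma \ref{L:pack}(2), \eqref{E:ch} and Lemma \ref{L:align} for the three terms. By \eqref{E:S},
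\[
\Bigl|\int T\,dx\Bigr|\leq S_j\leq C_5\bigl(\lambda_0^{-1}+D^{-1/2}\Lambda\bigr)\kappa(E),
\]
where $C_5$ depends only on $L$. As $E$ and $T$ are arbitrary, $\Lambda\leq C_5(\lambda_0^{-1}+D^{-1/2}\Lambda)$. Now choose $D\geq10$ with $C_5D^{-1/2}\leq1/2$. This fixes $\vartheta$ and $\lambda_0=\vartheta^{D+1}$ in terms of $L$. Since $\Lambda$ is finite, we conclude that $\Lambda\leq2C_5/\lambda_0$. \qed

\section{The proof of Corollaries \ref{C:1} and \ref{C:2}}\label{S:cor}

Let $u\in W^{m-1,\infty}(U;\R^N)$ and $\chi\in C_c^\infty(U)$. Then $L(\chi u)=\chi Lu+g$, where $g$ is bounded and compactly supported. By \eqref{E:inv},
\begin{equation}\label{E:cut}
K*(\chi Lu)=\nabla^{m-1}(\chi u)-K*g\in L^\infty(\R^d).
\end{equation}
If $Lu$ is nonzero and supported in $E$, choose $\chi$ with $\langle Lu,\chi\rangle\neq0$. Then \eqref{E:cut} shows that $\gamma_L(E)>0$. Conversely, if $\gamma_L(E)>0$, there is $T\neq0$ supported in $E$ with $K*T$ bounded. The function $u=\Gamma*T$, on a ball containing $E$, shows that $E$ is not $L$-removable. So $E$ is $L$-removable if and only if $\gamma_L(E)=0$.

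Corollary \ref{C:1} now follows from Theorems \ref{T:main}, \ref{T:B} and \ref{T:C}. Here we use that $\Capa$ is countably subadditive and that $\Sigma$ is closed under restriction to compact sets.

For Corollary \ref{C:2}, identify vector fields with $1$-forms, and suppose first that $\kappa(E)=0$. Then $E$ is removable for $\dd+\dd^*$. Statement (1) follows, because its equations say that $(\dd+\dd^*)v=0$. In (2), we have $\dv u=0$ in $U$, since $\dv u$ is a bounded function and $|E|=0$ by \eqref{E:leb}. The form $F=p+\dd u$ is bounded, and in $U$ we have
\[
(\dd+\dd^*)F=\dd p+\dd^*\dd u=\nabla p-\Delta u .
\]
This vanishes in $U\setminus E$, and hence in $U$.

Suppose now that $\kappa(E)>0$. Lemma \ref{L:dual} gives a measure $\mu\neq0$ on $E$ with $v=R*\mu$ bounded. Since $\curl v=0$ and $\dv v=\mu$, statement (1) fails. Next, let $(u_0,p_0)$ be the Stokeslet, so that $\nabla p_0-\Delta u_0=e\delta_0$ and $\dv u_0=0$ for a unit vector $e$. Then $k=(\nabla u_0,p_0)$ is a kernel, and Lemma \ref{L:dual} gives $\mu\neq0$ on $E$ with $k*\mu$ bounded. The pair $(u_0*\mu,p_0*\mu)$, on a ball containing $E$, shows that (2) fails. \qed

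\section{The proof of Theorem \ref{T:2}}

Let $E\subset U$ be compact with $\kappa(E)=0$, and suppose that $|\nu|(E)>0$. Using \eqref{E:cut} with $\chi=1$ near $E$, we may assume that $\nu$ is finite and compactly supported, with $\|K*\nu\|_\infty\leq1$. Write $\nu=b|\nu|$ with $|b|=1$. For $|\nu|$-almost every $x\in E$, setting $e=b(x)$, we have
\[
\int_{B(x,r)}|b-e\chi_E|\,d|\nu|=o\bigl(|\nu|(B(x,r))\bigr)\quad\text{as }r\to0.
\]
For $|\nu|$-almost every $x$ there are also radii $r_i\to0$ with $|\nu|(B(x,2r_i))\leq2^{d+1}|\nu|(B(x,r_i))$. Indeed, otherwise $|\nu|(B(x,r))=o(r^d)$, and this happens only on a $|\nu|$-null set.

Fix $x\in E$ with both properties. Take smooth functions $\varphi_i$ with $\chi_{B(x,r_i)}\leq\varphi_i\leq\chi_{B(x,2r_i)}$ and $|\nabla\varphi_i|\lesssim1/r_i$, and put $\mu_i=\varphi_i\chi_E|\nu|$. Then $\|\mu_i\|>0$ for large $i$, and $\|\varphi_i\nu-e\mu_i\|=o(\|\mu_i\|)$. By Lemma \ref{L:loc}, $\G(\varphi_i\nu)\leq C$ uniformly in $i$. Lemma \ref{L:pos}, with $H=E$ and $\lambda=C+1$, and Lemma \ref{L:weak} give
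\[
\|\mu_i\|\lesssim\Capa(E)+\|\varphi_i\nu-e\mu_i\|=o(\|\mu_i\|),
\]
which is a contradiction. This proves the first assertion.

For $t>0$, let $J_t$ be the set of $x\in U$ with $\limsup_{r\to0}r^{-n}|\nu|(B(x,r))>t$. By \cite[Theorem 6.9]{Ma}, $\H^n(A)\lesssim|\nu|(A)/t$ for Borel sets $A\subset J_t$. So $J_t$ has locally finite measure in $U$. If it were not rectifiable, it would contain a compact, purely unrectifiable set $E$ with $0<\H^n(E)<\infty$. By Theorem \ref{T:C} and the first assertion, $|\nu|(E)=0$, and hence $\H^n(E)=0$. This is impossible, so each $J_t$ is rectifiable, and so is $\bigcup_{i\geq1}J_{1/i}$. \qed

\end{document}
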